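\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\ve{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\wi}{\mathrm{w}}
\DeclareMathOperator{\tr}{tr}

\title{Finitary codings for the gradient of the Potts model\\ and the supercritical random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ray and Spinka showed that the gradient of the $q$-state Potts model on $\Z^d$ is a finitary factor of an i.i.d.\ process exactly when the free and wired random-cluster measures agree. We determine when this happens for all but finitely many pairs $(d,q)$ with $d,q\ge3$: the gradient is a finitary factor if and only if the temperature is not critical, and the coding radius can then be taken to have exponential tails. This rests on two results for the random-cluster model with integer $q$. For the same pairs, the infinite-volume measure is unique and exponentially mixing throughout the supercritical phase. For all $d\ge3$ and $q\ge2$, without exceptions, the slab threshold equals the critical point, as conjectured by Pisztora.
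\end{abstract}

\section{Introduction}\label{sec:intro}

A random field on $\Z^d$ is a \emph{finitary factor of an i.i.d.\ process}, or \emph{ffiid}, if it can be produced from i.i.d.\ variables by an equivariant rule which almost surely reads only finitely many of them to output a given coordinate. Van den Berg and Steif~\cite{vdBS} discovered that phase coexistence obstructs this property. In particular, the plus state of the low-temperature Ising model is not ffiid.

Ray and Spinka~\cite[Theorem~1.1]{RS} proved that the obstruction disappears on passing to the gradient: for every $\beta>\beta_c$, the gradient of the Ising model is ffiid with a coding radius having exponential tails. For the Potts model their theorem is conditional. It says that the gradient is ffiid if and only if the free and wired random-cluster measures $\phi^\fr$ and $\phi^\wi$ are equal, and they point out exponential tails only for large $\beta$. Our first result removes the condition and gives exponential tails at every non-critical temperature, apart from finitely many pairs $(d,q)$. Throughout the paper $q$ is an integer.

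\begin{thm}\label{thm:coding}
There is an absolute constant $N_0$ such that the following holds whenever $d,q\ge3$ and $d+q\ge N_0$.
\begin{itemize}
\item For every $\beta\ne\beta_c(d,q)$, the gradient of the $q$-state Potts model on $\Z^d$ is ffiid with a coding radius having exponential tails.
\item For $\beta=\beta_c(d,q)$, it is not ffiid.
\end{itemize}
\end{thm}

Our second result is the underlying statement about the random-cluster model. It is conjectured that $\phi^\fr=\phi^\wi$ for all $\beta>\beta_c$~\cite[Conjecture~5.34]{Gri}. For Potts models this is known when $d=2$~\cite[Theorem~6.17]{Gri}, when $q=2$~\cite{Bod06}, and, by Pirogov--Sinai theory, when $q$ is large as a function of $d$~\cite{LMMRS}. For fixed $q\ge3$ and large $d$, Biskup and Chayes~\cite{BC} proved that there is a first-order transition, but their bounds do not exclude further small jumps in the ordered phase. Exponential mixing in the whole supercritical phase was proved for $q=2$ by Duminil-Copin, Goswami and Raoufi~\cite{DGR}. With $\Lambda_n=[-n,n]^d\cap\Z^d$ and $e$ an edge at the origin, set
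\[ \Delta_n:=\phi^\wi_{\Lambda_n}(\omega_e=1)-\phi^\fr_{\Lambda_n}(\omega_e=1). \]

\begin{thm}\label{thm:fk}
Let $d,q\ge3$ and $d+q\ge N_0$. Then $\phi^\fr=\phi^\wi$ if and only if $\beta\neq\beta_c$. For every $\beta>\beta_c$, the sequence $\Delta_n$ decays exponentially.
\end{thm}

Our third result has no exceptional pairs. The \emph{slab threshold} $\hat\beta_c$ is the infimum of those $\beta$ for which there is an $L$ such that $\phi^\fr_{\Sigma}(0\leftrightarrow x)$ is bounded below, uniformly over the boxes $\Sigma=[-L,L]^{d-2}\times[-n,n]^2$ and over $x\in\Sigma$. Pisztora's coarse graining~\cite{Pis} applies above this threshold, which is conjectured to be $\beta_c$. The conjecture was proved by Grimmett and Marstrand~\cite{GM} for $q=1$ and by Bodineau~\cite{Bod05} for $q=2$. Severo~\cite{Sev} gave a second proof for $q=2$, and an analogue for real-valued spins was obtained recently in~\cite{GKPPS}. For general integer $q$, Duminil-Copin and Tassion~\cite{DT} derived a weaker locality statement from the infrared bound.

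\begin{thm}\label{thm:slab}
For all $d\ge3$ and $q\ge2$, we have $\hat\beta_c=\beta_c$.
\end{thm}

We expect Theorems~\ref{thm:coding} and~\ref{thm:fk} to hold for all $d,q\ge3$, but we do not prove this. We have not computed $N_0$, and the method does not reach a pair such as $d=q=3$.

\subsection{Outline of proof}

The main tool is the Gaussian domination bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}. We use it in its exponential form: linear functions of the spins have Laplace transforms no larger than those of a Gaussian free field.

For Theorem~\ref{thm:slab}, it is enough by~\cite{Sev} to show that the surface tension with free boundary conditions is positive. We work at a temperature where $\phi^\fr=\phi^\wi$. Most cells of a fixed size then have a dominant cluster. If the cells of a large block had different dominant clusters, coloring the clusters would make the magnetization vary across the block. Gaussian domination makes this costly, and the costs of different blocks multiply. Hence the interfaces in a free box have bounded total thickness, and a small sprinkling punctures them. This replaces the correlation inequalities used for the Ising model.

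For uniqueness, we take independent samples of the ordered Potts states built from $\phi^\fr$ and $\phi^\wi$, and consider a percolation on whose finite clusters the two samples can be exchanged. Such representations go back to van den Berg~\cite{vdB}, Chayes, Machta and Redner~\cite{CMR}, and Sheffield~\cite{She}. Gaussian domination shows that this percolation is subcritical once $d\beta$ exceeds an absolute constant. Otherwise $q$ is bounded and $d$ is large. Then, as in~\cite{BC}, both states are close to the mean-field solution, in which the branching number of the percolation turns out to be at most $\frac{64}{45}\log2<1$.

Gaussian domination is not available under general boundary conditions, so exponential mixing needs a further argument. We bound the number of disagreements inside a box by a relative entropy, and the relative entropy by the number of disagreements on the boundary of the box. Disagreements must therefore die out rapidly as one moves inwards.

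\subsection{Coding definitions and notation}

A \emph{coding} of a random field $X$ is a measurable map, commuting with all automorphisms of $\Z^d$, which sends an i.i.d.\ process $(Y_v)_{v\in\Z^d}$ to a field with the law of $X$. Its \emph{coding radius} is the least $r$ such that the variables within distance $r$ of the origin determine the output there. The field is ffiid if some coding has an almost surely finite radius.

The Potts model has colors $0,\dots,q-1$ and gives weight $e^\beta$ to each monochromatic edge, where $\beta>0$. Its \emph{gradient} is the field $\sigma_v-\sigma_u \bmod q$ on oriented edges $(u,v)$, where $\sigma$ is drawn from the Gibbs state with constant boundary condition $0$. We always assume that $d\ge3$, and we write
\[ p:=1-e^{-\beta},\qquad J:=2d\beta . \]
Distances $|x-y|$ and diameters refer to the supremum norm, $\Lambda_n(x):=x+\Lambda_n$, and $\partial\Lambda$ is the inner vertex boundary. The random-cluster measure $\phi^\xi_\Lambda$ with parameters $p,q$ lives on the edges with both endpoints in $\Lambda$. Its boundary condition $\xi$ is a partition of $\partial\Lambda$.

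\paragraph{Organization.}
Section~\ref{sec:prelim} collects the basic tools. Section~\ref{sec:slab} proves Theorem~\ref{thm:slab} and Section~\ref{sec:unique} proves uniqueness; these two sections are independent. Section~\ref{sec:mixing} proves exponential mixing and completes the proofs of Theorems~\ref{thm:coding} and~\ref{thm:fk}. Section~\ref{sec:open} lists open questions.

\section{The Potts and random-cluster models}\label{sec:prelim}

\subsection{Standard facts}

The following can be found in~\cite[Chapters~3--5]{Gri}. Given the edges outside a box $\Lambda$, the law inside is $\phi^\xi_\Lambda$ with $\xi$ the induced partition, and this law lies stochastically between $\phi^\fr_\Lambda$ and $\phi^\wi_\Lambda$. The limits $\phi^\fr,\phi^\wi$ are translation-invariant and mixing, and have at most one infinite cluster, whose densities we denote by $\theta^\fr,\theta^\wi$. Both densities vanish for $\beta<\beta_c$ and are positive for $\beta>\beta_c$. As functions of $\beta$, the measure $\phi^\fr$ is left-continuous, while $\phi^\wi$ and $\theta^\wi$ are right-continuous.

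The two measures coincide if and only if their edge marginals do. This is the case for all $\beta<\beta_c$ and for all but countably many $\beta$. When they coincide we write $\phi$ and $\theta$, and then $\phi^\xi_{\Lambda_n}[f]\to\phi[f]$ uniformly in $\xi$ for every local function $f$.

For $\#\in\{\fr,\wi\}$, sample $\omega$ from $\phi^\#$, give the finite clusters independent uniform colors, and give the infinite cluster color $0$. Let $\mu^\#$ be the law of the resulting coloring $\sigma$. Let $\bar\mu^\#$ be the law obtained when the infinite cluster also gets a uniform color. Then $\mu^\#$ is mixing. It is an ergodic component of the Potts Gibbs measure $\bar\mu^\#$, and so is itself a Gibbs measure. Given $\sigma$, the configuration $\omega$ is Bernoulli percolation with parameter $p$ on the monochromatic edges. Indeed, this is the Edwards--Sokal coupling for $\bar\mu^\#$, and the color of the infinite cluster is almost surely a function of $\sigma$.

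Let $e_0,\dots,e_{q-1}$ be the standard basis of $\R^q$. Set $S_x:=e_{\sigma_x}$, with coordinates $S^a_x=\1_{\{\sigma_x=a\}}$. The mean of $S_x$ under $\mu^\#$ is $\pi(\theta^\#)$, where
\[ \pi(t):=te_0+\tfrac{1-t}q(1,\dots,1). \]

\begin{lemma}\label{lem:conc}
Let $f$ be a $[0,1]$-valued function of the edges in $\Lambda_r$, and let $f_x$ be its translate by $x$. Suppose that $|\phi^\xi_{\Lambda_r}[f]-\bar f|\le\eta$ for all $\xi$. Then for every box $\Lambda$, every $\xi$ and every probability vector $(a_x)$ on $\{x:\Lambda_r(x)\subset\Lambda\}$,
\[ \phi^\xi_\Lambda\Big(\Big|\sum_xa_xf_x-\bar f\Big|>2\eta\Big)\le2\exp\Big(-\frac{2\eta^2}{(2r+1)^d\max_xa_x}\Big). \]
\end{lemma}
\begin{proof}
Split the sites into $M=(2r+1)^d$ classes modulo $2r+1$. Within a class the boxes $\Lambda_r(x)$ are disjoint, so the conditional mean of each $f_x$ given the others is within $\eta$ of $\bar f$. Hoeffding's lemma within each class and H\"older's inequality across classes give
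\[ \phi^\xi_\Lambda\big[e^{\pm\lambda(\sum a_xf_x-\bar f)}\big]\le e^{\lambda\eta+M\lambda^2\sum a_x^2/8},\qquad\lambda>0. \]
Now apply Markov's inequality and optimize over $\lambda$.
\end{proof}

\subsection{Gaussian domination}

Let $P$ be the transition matrix of simple random walk on $\Z^d$. Set $G_T:=\sum_{0\le t<T}P^t$ and $G:=G_\infty$. For $h\colon\Z^d\to\R^q$, let $|h|$ denote the pointwise Euclidean norm.

\begin{lemma}\label{lem:gd}
Let $\mu\in\{\mu^\fr,\mu^\wi\}$, let $\pi$ be the mean of $S_x$ under $\mu$, and let $h\colon\Z^d\to\R^q$ be finitely supported. Then
\begin{equation}\label{eq:gd}
\mu\big[e^{\langle h,S-\pi\rangle}\big]\le e^{\langle h,Gh\rangle/(2J)}.
\end{equation}
Moreover, set $\bar S:=P^TS$ if $T\in\N$ and $\bar S:=\pi$ if $T=\infty$. Then
\begin{equation}\label{eq:gdT}
\mu\big[e^{\langle h,S-\bar S\rangle}\big]\le e^{\langle|h|,G_{2T}|h|\rangle/(2J)}.
\end{equation}
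\end{lemma}
\begin{proof}
We have $\1_{\{\sigma_x=\sigma_y\}}=1-\frac12\|S_x-S_y\|^2$. Gaussian domination~\cite{FSS} (see also~\cite{Bis}) therefore states that the Potts measure $\nu$ on a torus of even side satisfies
\begin{equation}\label{eq:torus}
\nu\big[e^{J\langle(I-P)g,S\rangle}\big]\le e^{\frac J2\langle g,(I-P)g\rangle}
\end{equation}
for every $\R^q$-valued $g$. From now on $g$ is finitely supported.

If percolation measures converge locally to a measure with at most one infinite cluster, then their uniform cluster colorings converge too. This is because, in the limit, the connections among finitely many vertices are almost surely decided in a finite box. When $\phi^\fr=\phi^\wi$, the torus random-cluster measures converge to $\phi$, so \eqref{eq:torus} holds for $\bar\mu^\fr=\bar\mu^\wi$. By one-sided continuity, it holds for $\bar\mu^\fr$ and $\bar\mu^\wi$ at every $\beta$.

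Let $F(g)$ be the ratio of the left side of \eqref{eq:torus} to the right side when $\nu=\mu$. Since $\mu^\#\le q\bar\mu^\#$, we have $F\le q$. By mixing, $F(g+g(\cdot-z))\to F(g)^2$ as $z\to\infty$. Thus $(\sup F)^2\le\sup F$, which gives $F\le1$.

For finite $T$, take $g=J^{-1}G_Th$. Since $(I-P)G_T=I-P^T$, we obtain
\[ \mu\big[e^{\langle h,S-P^TS\rangle}\big]\le e^{\langle h,(G_T-P^TG_T)h\rangle/(2J)}. \]
As $G_T+P^TG_T=G_{2T}$, this gives \eqref{eq:gdT} for finite $T$. Now let $T\to\infty$. By mixing, $P^TS\to\pi$ in probability at each site, and by transience, $G_T-P^TG_T\to G$ entrywise. This gives \eqref{eq:gd}, and with it the case $T=\infty$.
\end{proof}

The next consequence is well known (compare~\cite{ADS}).

\begin{corollary}\label{cor:free}
$\theta^\fr(\beta_c)=0$.
\end{corollary}
\begin{proof}
Letting $\beta\uparrow\beta_c$ shows that \eqref{eq:gd} holds at $\beta_c$ with $\bar\mu^\fr$ in place of $\mu$ and $\pi(0)$ in place of $\pi$. Expanding to second order,
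\[ \bar\mu^\fr\big[((P^TS^0)_0-\tfrac1q)^2\big]\le J^{-1}P^{2T}G(0,0)\to0\qquad\text{as }T\to\infty. \]
The left side is at least $\frac1q(1-\frac1q)^2\theta^\fr(\beta_c)^2$.
\end{proof}

\section{The slab threshold}\label{sec:slab}

Let $\mathsf D_n$ be the event that no open path in $\Lambda_n$ joins its top and bottom faces. We use the following consequence of~\cite[Theorem~1.3]{Sev}, which holds for all real cluster weights at least $1$.

\begin{thm}[Severo]\label{thm:severo}
If $\phi^\fr_{\Lambda_n}(\mathsf D_n)\le e^{-cn^{d-1}}$ for some $c>0$ and infinitely many $n$, then $\beta\ge\hat\beta_c$.
\end{thm}

\subsection{A Peierls estimate}

Fix $\beta>\beta_c$ with $\phi^\fr=\phi^\wi$, and integers $\ell,L\ge2$ with $\ell$ dividing $L$. A \emph{cell} is a cube $x+[0,\ell)^d$ with $x\in\ell\Z^d$. A \emph{block} is a cube $B_z=Lz+[0,2L)^d$ with $z\in\Z^d$.

Consider a configuration $\omega$ in $\Lambda_n$. For a cluster $\cC$ and a cell $b$, set $\rho_\cC(b):=|\cC\cap b|/|b|$. We say that $\cC$ \emph{owns} $b$ if $\rho_\cC(b)\ge\rho_{\cC'}(b)+\theta/2$ for every other cluster $\cC'$. A block is \emph{good} if a single cluster owns more than $3/4$ of its cells, and \emph{bad} otherwise. When $z$ and $z'$ are neighbors, $B_z$ and $B_{z'}$ share half of their cells. So if both are good, they are good because of the same cluster.

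\begin{prop}\label{prop:peierls}
There is a constant $C$ such that, for every $\ve>0$, one can choose $\ell$ and $L$ so that
\[ \phi^\fr_{\Lambda_n}(B_z\text{ is bad for all }z\in Z)\le e^{Cn^{d-1}}\ve^{|Z|} \]
for all $n$ and all $Z\subset\{z:B_z\subset\Lambda_n\}$.
\end{prop}

\begin{proof}
\emph{Step 1: most cells are owned.}
Let $b=[0,\ell)^d$, and let $D$ be the set of its vertices whose cluster has more than $\ell$ vertices. Call $b$ \emph{nice} if $|D|\le1.1\theta|b|$ and some $0.9\theta|b|$ vertices of $D$ are connected to one another in $\Lambda_{r_0}$. This is a local event, and we define it for other cells by translation. If $\ell\le0.2\theta|b|$, then a nice cell is owned, since every other cluster has at most $0.2\theta|b|$ vertices in it.

The ergodic theorem and the uniqueness of the infinite cluster show that, for every large $\ell$, there is an $r_0$ with $\phi(b\text{ is nice})\ge0.99$. Since $\phi^\fr=\phi^\wi$, there is then an $r$ such that the event is determined in $\Lambda_r$ and $\phi^\xi_{\Lambda_r}(b\text{ is nice})\ge0.98$ for all $\xi$.

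Call a block $B$ \emph{smooth} if at least $9/10$ of its cells $x+b$ are nice and satisfy $\Lambda_r(x)\subset B$. This depends only on the edges in $B$. By Lemma~\ref{lem:conc}, the conditional probability that $B$ is not smooth, given all other edges, is at most some $\ve_1(L)$ which tends to $0$ as $L\to\infty$ with $\ell$ fixed.

\emph{Step 2: the magnetization varies in a smooth bad block.}
Color the clusters of $\omega\sim\phi^\fr_{\Lambda_n}$ independently and uniformly. This gives a sample $\sigma$ of the free Potts measure in $\Lambda_n$. Let $M_b$ be the average of $S^0$ over a cell $b$. If $b$ and $b'$ have different owners, then one of the two owners satisfies $|\rho_\cC(b)-\rho_\cC(b')|\ge\theta/2$. Hence
\[ \E[(M_b-M_{b'})^2\mid\omega]=\frac{q-1}{q^2}\sum_\cC(\rho_\cC(b)-\rho_\cC(b'))^2\ge\frac{\theta^2}{8q}. \]
In a smooth bad block, the proportion of ordered pairs of cells with different owners is at least $\frac9{10}(\frac9{10}-\frac34)>\frac1{10}$.

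Let $\Pi_B$ be the orthogonal projection of $\ell^2(\Z^d)$ onto the functions which are supported in $B$, are constant on cells and sum to zero. Set $V:=(2L)^d$. Then $\|\Pi_BS^0\|^2$ is $V/2$ times the average of $(M_b-M_{b'})^2$ over ordered pairs of cells of $B$. Therefore
\begin{equation}\label{eq:varies}
\E[\|\Pi_BS^0\|^2\mid\omega]\ge aV\quad\text{if $B$ is smooth and bad},\qquad\text{where }a:=\frac{\theta^2}{160q}.
\end{equation}

\emph{Step 3: such variations are costly.}
Take $m$ disjoint blocks and let $\Pi$ be the sum of their projections. We claim that, for some $C_1=C_1(d)$,
\begin{equation}\label{eq:norms}
\|\Pi G\Pi\|\le C_1L^2,\qquad\tr(\Pi G\Pi)\le C_1\ell^{2-d}mV.
\end{equation}
Let $h$ be in the range of $\Pi$ and put $f:=Gh$. As $h$ sums to zero on each block, the Poincar\'e inequality in the blocks gives
\[ \langle h,f\rangle\le CL\|h\|\Big(\sum_{\text{edges }xy}(f_x-f_y)^2\Big)^{1/2}=CL\|h\|\sqrt{2d\langle h,f\rangle}. \]
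This is the first bound. For the second, the range of $\Pi$ lies in the span of the $mV\ell^{-d}$ orthonormal functions $|b|^{-1/2}\1_b$, and $\langle\1_b,G\1_b\rangle\le C\ell^2|b|$.

Fix $\ell$ large enough for Step~1 and such that $C_1\ell^{2-d}\le aJ/4$. Set $\lambda:=J/(2C_1L^2)$, and let $g$ be a standard Gaussian vector in the range of $\Pi$. Since $g$ sums to zero, \eqref{eq:gd} with $h=\sqrt\lambda\,ge_0$ gives
\[ \mu^\fr\big[e^{\frac\lambda2\|\Pi S^0\|^2}\big]=\E\,\mu^\fr\big[e^{\sqrt\lambda\langle g,S^0\rangle}\big]\le\E\,e^{\frac\lambda{2J}\langle g,Gg\rangle}=\det\big(I-\tfrac\lambda J\Pi G\Pi\big)^{-1/2}\le e^{\lambda amV/4}. \]
The last step uses \eqref{eq:norms} and $(1-t)^{-1/2}\le e^t$ on $[0,\frac12]$.

By the Gibbs property, the free Potts measure in $\Lambda_n$ has density at most $e^{Cn^{d-1}}$ with respect to the marginal of $\mu^\fr$, where $C=C(d,\beta)$. On the other hand, if all $m$ blocks are smooth and bad, then \eqref{eq:varies} and Jensen's inequality give $\E[e^{\frac\lambda2\|\Pi S^0\|^2}\mid\omega]\ge e^{\lambda amV/2}$. It follows that
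\[ \phi^\fr_{\Lambda_n}(\text{all $m$ blocks are smooth and bad})\le e^{Cn^{d-1}}\ve_2(L)^m,\qquad\ve_2(L):=e^{-\lambda aV/4}. \]
Since $\lambda V$ is of order $L^{d-2}$, we have $\ve_2(L)\to0$.

Finally, any nonempty $Z$ contains $m\ge2^{-d}|Z|$ sites with disjoint blocks. If these are all bad, then either at least half of them are not smooth, or at least half are smooth and bad. This has probability at most $2^me^{Cn^{d-1}}(\ve_1^{m/2}+\ve_2^{m/2})$, and it remains to take $L$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slab}}

Clearly $\hat\beta_c\ge\beta_c$. Let $\beta'>\beta_c$, and choose $\beta\in(\beta_c,\beta')$ at which $\phi^\fr=\phi^\wi$. Sample $\omega$ from $\phi^\fr_{\Lambda_n}$ at $\beta$, and let $\gamma$ be an independent Bernoulli percolation of density $\delta$. For some $\delta>0$ independent of $n$, the measure $\phi^\fr_{\Lambda_n}$ at $\beta'$ dominates $\omega\cup\gamma$ (see~\cite[Section~2.2]{Sev}). By Theorem~\ref{thm:severo}, it suffices to prove that
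\begin{equation}\label{eq:tension}
\P(\omega\cup\gamma\in\mathsf D_n)\le e^{-cn^{d-1}}\qquad\text{for infinitely many }n.
\end{equation}

Let $n$ be a multiple of $L$. Then $Q:=\{z:B_z\subset\Lambda_n\}$ is a cube of side $N=2n/L-1$. Call $z\in Q$ an \emph{obstacle} if $B_z$ is bad in $\omega$ or if $z$ lies in the top or bottom layer of $Q$. Two sites are \emph{$*$-adjacent} if they are at distance $1$. Let $W$ be the union of the $*$-components of obstacles which have at least $N^{d-1}$ sites.

A possible value of $W$ with $s$ sites has at most $s/N^{d-1}$ components. By the usual count of lattice animals, there are at most $C_2^s$ such values, where $C_2=C_2(d)$. Choose $\ell,L$ from Proposition~\ref{prop:peierls} with $\ve=1/(2C_2)$. For a large constant $K$,
\begin{equation}\label{eq:W}
\P(|W|>KN^{d-1})\le e^{Cn^{d-1}}\ve^{-2N^{d-1}}\sum_{s>KN^{d-1}}2^{-s}\le e^{-N^{d-1}}.
\end{equation}

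Call $z$ \emph{repaired} if every edge of $\Lambda_n$ with an endpoint in $B_z$ is open in $\gamma$. Suppose that a nearest-neighbor path in $Q$ from the bottom layer to the top layer avoids all unrepaired obstacles. Then $\omega\cup\gamma\notin\mathsf D_n$. Indeed, consecutive good blocks have the same cluster, the cluster of a good block meets each neighboring block, and the two end blocks are repaired.

Thus, on $\{\omega\cup\gamma\in\mathsf D_n\}$, the unrepaired obstacles separate the top of $Q$ from its bottom. Some $*$-connected subset of them does the same, because outer boundaries of connected sets in a box are $*$-connected~\cite{Tim}. (Add an obstacle-free layer above and below $Q$, and take the boundary of the cluster of the lower layer as seen from the upper one.) This subset meets each of the $N^{d-1}$ vertical lines of $Q$, so it lies in $W$. Consequently, every vertical line contains an unrepaired site of $W$.

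Now condition on $\omega$ and suppose that $|W|\le KN^{d-1}$. At least half of the vertical lines contain at most $2K$ sites of $W$. Among them are $\frac12 3^{1-d}N^{d-1}$ lines at mutual distance at least $3$. Independently for each of these, all of its sites in $W$ are repaired with probability at least $\delta^{4dK(2L)^d}$. Together with \eqref{eq:W}, this proves \eqref{eq:tension}. \qed

\subsection{Coarse graining}

Call $\Lambda_k(x)$ \emph{regular} if the restriction of $\omega$ to it has a cluster touching all $2d$ faces and no other cluster of diameter at least $k$. Pisztora~\cite[Theorem~3.1]{Pis} proved that, for $\beta>\hat\beta_c$,
\begin{equation}\label{eq:pisztora}
\phi^\xi_{\Lambda_{2k}}(\Lambda_k\text{ is not regular})\le Ce^{-ck}\qquad\text{for all $k$ and $\xi$}.
\end{equation}
By Theorem~\ref{thm:slab}, this holds for all $\beta>\beta_c$. We use it together with two deterministic observations.
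\begin{itemize}
\item[(R1)] If $\Lambda_k$ and $\Lambda_{k+1}$ are regular, then their large clusters are nested.
\item[(R2)] Let $A$ be connected, with $\Lambda_k(x)$ regular for all $x\in A$. Then all $x\in A$ with $x\leftrightarrow\partial\Lambda_k(x)$ are connected to one another within distance $k$ of $A$.
\end{itemize}
The second holds because the large clusters of two regular boxes with neighboring centers intersect.

\section{Uniqueness of the random-cluster measure}\label{sec:unique}

Let $\mu,\mu'\in\{\mu^\fr,\mu^\wi\}$ have one-site means $\pi,\pi'$, and let $\sigma\sim\mu$ and $\sigma'\sim\mu'$ be independent. Primes refer to the second sample.

\subsection{A graphical representation}

We consider two percolation processes. In both, the edges are open independently given $(\sigma,\sigma')$, with probabilities
\begin{align*}
p_{xy}&=p\,\1_{\{\sigma_x=\sigma_y=0\}}&&\text{(the \emph{zero percolation})},\\
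p_{xy}&=1-\exp\big(-\beta\,[(S_x-S'_x)\cdot(S_y-S'_y)]_+\big)&&\text{(the \emph{swap percolation})}.
\end{align*}
In both cases $p_{xy}\le2\beta=J/d$. The zero percolation is the color-$0$ part of the random-cluster configuration, so it has an infinite cluster when $\beta>\beta_c$. The swap percolation has the following standard property.

\begin{lemma}\label{lem:swap}
Let $\sigma,\sigma'$ be independent samples of any two measures satisfying the Potts Gibbs property in a finite set $\Lambda$. Let $\tilde\sigma$ equal $\sigma'$ at the vertices of $\Lambda$ which are not connected to $\Lambda^c$ in the swap percolation, and equal $\sigma$ elsewhere. Then $\tilde\sigma$ has the same law as $\sigma$.
\end{lemma}
\begin{proof}
Condition on both samples outside $\Lambda$. For an edge $xy$ meeting $\Lambda$, set $u=S_x\cdot S_y+S'_x\cdot S'_y$ and $v=S_x\cdot S'_y+S'_x\cdot S_y$. In the joint law of spins and edges, this edge has weight $e^{\beta\min(u,v)}$ if it is closed and $e^{\beta u}-e^{\beta\min(u,v)}$ if it is open. Exchanging the samples at both endpoints fixes $u$ and $v$, and exchanging them at one endpoint interchanges $u$ and $v$. So exchanging them on all clusters contained in $\Lambda$ is a weight-preserving involution.
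\end{proof}

We need a strong form of absence of percolation. Given $\eta>0$ and $T\in\N\cup\{\infty\}$, define $\bar S,\bar S'$ as in Lemma~\ref{lem:gd}. Call $x$ \emph{typical} if
\[ \|\bar S_y-\pi\|_\infty\le\eta\quad\text{and}\quad\|\bar S'_y-\pi'\|_\infty\le\eta\qquad\text{for $y=x$ and all neighbors $y$ of $x$}. \]
Set $L_j:=20^jd^4$. Let $\cA_j(z)$ be the event that an open path of typical vertices joins $\Lambda_{L_j}(z)$ to $\partial\Lambda_{2L_j}(z)$. We call the percolation \emph{strongly subcritical} if there is an $\eta>0$ such that
\begin{equation}\label{eq:strong}
\P\Big(\bigcap_{z\in Z}\cA_j(z)\Big)\le2^{-2^j|Z|}
\end{equation}
for all $T$, all $j\ge0$ and all finite $Z\subset L_j\Z^d$ whose points are at mutual distance at least $2T+12L_j$. When $T=\infty$, every vertex is typical, so taking $Z=\{0\}$ shows that there is no infinite cluster. Finite $T$ will be needed in Section~\ref{sec:mixing}.

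\begin{thm}\label{thm:unique}
There is an absolute constant $N_0$ such that, if $d,q\ge3$, $d+q\ge N_0$ and $\beta>\beta_c$, then $\theta^\fr\ge1/4$ and the swap percolation of $(\mu^\fr,\mu^\wi)$ is strongly subcritical. In particular, $\mu^\fr=\mu^\wi$ and $\phi^\fr=\phi^\wi$.
\end{thm}

\subsection{Reduction to short paths}

Set $m:=d^2$. In this subsection all constants are absolute.

\begin{lemma}\label{lem:green}
We have $G(x,y)\le Cd/(1+|x-y|)$. If $f$ is supported on at most $m$ sites, then
\[ \langle f,Gf\rangle\le C\|f\|^2\qquad\text{and}\qquad\langle Pf,GPf\rangle\le Cd^{-1/3}\|f\|^2 . \]
\end{lemma}
\begin{proof}
Project the walk onto three coordinates, including one in which $|x-y|$ is attained. The projection is a simple random walk on $\Z^3$ which moves with probability $3/d$ at each step. This gives the first bound, and hence the other two when $d\le4$.

Let $d\ge5$ and $\hat P(k)=\frac1d\sum_i\cos k_i$. Integrals are against the uniform probability measure on the torus. The steps of a closed walk can be matched in opposite pairs, so $\int\hat P^{12}=P^{12}(0,0)\le Cd^{-6}$. By Jensen's inequality, $\int(1-\hat P)^{-2}$ is at most its value for $d=5$, which is finite. By Cauchy--Schwarz, $\int\hat P^6/(1-\hat P)\le Cd^{-3}$. Separating the cases $|t|\le d^{-1/6}$ and $|t|>d^{-1/6}$, we see that
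\[ \frac{t^2}{1-t}\le5d^{-1/3}+d^{2/3}\frac{t^6}{1-t}\qquad\text{for }-1\le t<1 . \]
Put $t=\hat P$ and integrate against $|\hat f|^2$, using $|\hat f|^2\le d^2\|f\|^2$ in the last term. This gives the third bound. The second follows from $G=I+P+PGP$.
\end{proof}

Let $C_0$ be a large absolute constant, fixed in the next proof. Call a finite set $X\subset\Z^d$ \emph{$T$-spread} if the boxes $\Lambda_m(x)$, $x\in X$, are disjoint, and every set $K=\bigcup_{x\in X}K_x$ with $K_x\subset\Lambda_m(x)$ and $|K_x|\le m$ satisfies
\begin{equation}\label{eq:thin}
\langle\1_K,G_{2T}\1_K\rangle\le C_0|K|,\qquad\langle P\1_K,G_{2T}P\1_K\rangle\le C_0d^{-1/3}|K|.
\end{equation}
We call these sets $K$ \emph{thin}. Subsets of thin sets are thin. Let $E_x$ be the event that $x$ starts an open self-avoiding path of $m$ edges whose vertices are typical.

\begin{lemma}\label{lem:renorm}
The percolation is strongly subcritical if, for some $\eta>0$, all $T$ and all $T$-spread $X$,
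\begin{equation}\label{eq:seed}
\P\Big(\bigcap_{x\in X}E_x\Big)\le d^{-20d|X|}.
\end{equation}
\end{lemma}
\begin{proof}
We use a binary tree of scales, as in R\'ath~\cite{Rath}. For $z\in L_j\Z^d$ we define a family $\cX_j(z)$ of sets. The family $\cX_0(z)$ consists of the singletons in $\Lambda_{L_0}(z)$. For $j\ge1$, the family $\cX_j(z)$ consists of the unions $X_1\cup X_2$ with $X_i\in\cX_{j-1}(z_i)$, where
\[ z_1,z_2\in L_{j-1}\Z^d\cap\Lambda_{41L_{j-1}}(z),\qquad|z_1-z_2|\ge18L_{j-1}. \]
By induction, each member of $\cX_j(z)$ lies in $\Lambda_{3L_j}(z)$ and has $2^j$ points, and its two halves are at distance at least $12L_{j-1}$. Also
\[ |\cX_j(z)|\le\big(83^{2d}(3d^4)^d\big)^{2^j}\le d^{14d\cdot2^j}. \]

Every path meeting both $\Lambda_{L_j}(z)$ and $\partial\Lambda_{2L_j}(z)$ contains a member of $\cX_j(z)$. To see this, take vertices of the path at distances exactly $L_j$ and $2L_j$ from $z$, round them to points $z_1,z_2$ of $L_{j-1}\Z^d$, and use induction. The path has diameter at least $L_0\ge2m$. So if it is open and typical, then $E_x$ holds at each of its vertices.

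Let $Z$ be as in \eqref{eq:strong}, and let $X$ be a union of one member of $\cX_j(z)$ for each $z\in Z$. We check that $X$ is $T$-spread. The boxes $\Lambda_m(x)$ are clearly disjoint. Expand the two quadratic forms in \eqref{eq:thin} over pairs $(K_x,K_{x'})$. The terms with $x=x'$ are bounded by Lemma~\ref{lem:green}. The terms in which $x,x'$ come from different $z$ vanish, since $G_{2T}$ has range less than $2T$. For a given $x$ and $1\le i\le j$, there are $2^{i-1}$ points $x'$ which split from $x$ at level $i$, and for these $\Lambda_{m+1}(x)$ and $\Lambda_{m+1}(x')$ are at distance at least $L_{i-1}$. So the remaining terms contribute at most
\[ |K|\sum_{i\ge1}2^{i-1}m\,\frac{Cd}{L_{i-1}}\le\frac{2C}d|K|. \]
Thus \eqref{eq:thin} holds with an absolute $C_0$. A union bound over $X$ now gives \eqref{eq:strong}.
\end{proof}

\subsection{Large $J$}

\begin{prop}\label{prop:largeJ}
There is an absolute constant $J_0$ such that the following holds when $J\ge J_0$. If $\pi_0\le\frac12$, the zero percolation is strongly subcritical. If $\pi_0,\pi'_0\ge\frac12$, the swap percolation is strongly subcritical.
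\end{prop}
\begin{proof}
Take $\eta=\frac14$. Call $x$ \emph{deviant} if $|S^0_x-\bar S^0_x|\ge\frac14$ in at least one of the two samples. Every typical endpoint $x$ of an open edge is deviant. In the first case this is because $\sigma_x=0$ and $\bar S^0_x\le\frac34$. In the second, $\sigma_x\ne\sigma'_x$, so in one of the samples $S^0_x=0$ while $\bar S^0_x\ge\frac14$.

Let $K$ be thin. There are $4^{|K|}$ ways to choose a sample and a sign for the deviation at each site of $K$. Given such a choice, apply \eqref{eq:gdT} to each sample, with $h_x=\pm te_0$ at the sites assigned to it. By \eqref{eq:thin}, with $t=J/(4C_0)$,
\[ \P(\text{all of $K$ is deviant})\le4^{|K|}e^{-t|K|/4+t^2C_0|K|/(2J)}=\big(4e^{-J/(32C_0)}\big)^{|K|}. \]
From each $x\in X$ there are at most $(2d)^m$ paths of $m$ edges. Given the spins, each is open with probability at most $(J/d)^m$. Taking $K_x$ to be the first $m$ vertices of the path from $x$, we get
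\[ \P\Big(\bigcap_{x\in X}E_x\Big)\le\big(8Je^{-J/(32C_0)}\big)^{m|X|}. \]
For $J$ above an absolute constant, this is at most $e^{-20d^2|X|}$, which gives \eqref{eq:seed}.
\end{proof}

\subsection{High dimensions}

Fix $q\ge3$. For a probability vector $v\in\R^q$ with Shannon entropy $H(v)$, set
\[ \Phi_J(v):=H(v)+\tfrac J2\|v\|^2. \]
The maximizers of $\Phi_J$ are known~\cite[Theorem~2.1]{EW}. Let $J_*:=2\frac{q-1}{q-2}\log(q-1)$. The uniform vector is a maximizer exactly when $J\le J_*$. Other maximizers exist exactly when $J\ge J_*$. They are the permutations of a single vector $\pi(t_J)$, where
\begin{equation}\label{eq:mf}
t_J=\frac{r-1}{r+q-1}\ge\frac{q-2}{q-1},\qquad r:=e^{Jt_J}\ge(q-1)^2 .
\end{equation}
For colors $a,b$, let $w(a,b):=\frac45$ if both are non-zero, and $w(a,b):=1$ otherwise.

\begin{lemma}\label{lem:branching}
Let $v=\pi(t)$ maximize $\Phi_J$, where $t\in[0,1]$. If $t=0$, then $Jv_0<0.93$. If $t>0$, then for all colors $a,b$,
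\[ J\sum_{a',b'}v_{a'}v_{b'}\,[(e_a-e_b)\cdot(e_{a'}-e_{b'})]_+\,\frac{w(a',b')}{w(a,b)}\le\tfrac{64}{45}\log2<0.986 . \]
\end{lemma}
\begin{proof}
The function $\psi(u):=\frac{2u\log u}{u^2-1}=\frac{\log u}{\sinh\log u}$ decreases on $(1,\infty)$, and $\psi(2)=\frac43\log2<0.93$. If $t=0$, then $Jv_0\le J_*/q=\psi(q-1)\le\psi(2)$.

Let $t>0$. By \eqref{eq:mf}, $v_1=1/(r+q-1)$, $v_0=rv_1$ and $Jv_1^2=\frac{\log r}{(r-1)(r+q-1)}$. The sum vanishes if $a=b$. If $a\ne b$, the bracket equals $2$ at $(a',b')=(a,b)$, equals $1$ at $(a,c)$ and $(c,b)$ for $c\notin\{a,b\}$, and vanishes otherwise. The left side is therefore
\[ Jv_1^2\big(qr+\tfrac45(q-2)\big)\quad\text{if }0\in\{a,b\},\qquad Jv_1^2\big(\tfrac52r+2(q-2)\big)\quad\text{if }0\notin\{a,b\}. \]
Since $r\ge4$ and $q\ge3$, the first expression is the larger. For fixed $r$, the ratio $(qr+\frac45(q-2))/(r+q-1)$ increases with $q$. With $u:=\sqrt r\ge2$ we have $q\le u+1$, so the first expression is at most
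\[ \psi(u)\Big(1+\frac{4(u-1)}{5u^2(u+1)}\Big). \]
Both factors decrease on $[2,\infty)$, and the value at $u=2$ is $\frac{16}{15}\cdot\frac43\log2$.
\end{proof}

\begin{prop}\label{prop:highd}
Let $\hat J>0$ and let $v=\pi(t)$ maximize $\Phi_{\hat J}$, where $t\in[0,1]$. There exist $\eta>0$ and $d_0$ with the following property. Suppose that $d\ge d_0$ and that $|J-\hat J|$, $\|\pi-v\|_\infty$ and $\|\pi'-v\|_\infty$ are at most $\eta$. Then the zero percolation is strongly subcritical if $t=0$, and the swap percolation is strongly subcritical if $t>0$.
\end{prop}
\begin{proof}
We use the same $\eta$ in the definition of typical vertices, and take $\eta\le\min(1,\hat J/2)$. This time, call $x$ \emph{deviant} if for some colors $a,b$,
\begin{equation}\label{eq:deviant}
\big|P[(S^a-\bar S^a)S'^b](x)\big|>\eta\qquad\text{or}\qquad\big|P[\bar S^a(S'^b-\bar S'^b)](x)\big|>\eta .
\end{equation}

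\emph{Deviant vertices are rare.}
Let $K$ be thin. For each $x\in K$, choose one of the two alternatives in \eqref{eq:deviant}, colors $a_x,b_x$ and a sign $\epsilon_x$. There are $(4q^2)^{|K|}$ choices. In each, one alternative is used on a set $K'$ with $|K'|\ge|K|/2$. If it is the first, condition on $\sigma'$ and apply \eqref{eq:gdT} with
\[ h_y=\lambda\sum_{x\in K'}\epsilon_xP(x,y)S'^{b_x}_ye_{a_x},\qquad\text{so that }|h|\le\lambda P\1_{K'} . \]
By \eqref{eq:thin}, the chosen deviations have probability at most
\[ \exp\big(-\lambda\eta|K'|+\lambda^2C_0d^{-1/3}|K'|/(2J)\big). \]
If it is the second alternative, condition on $\sigma$ and argue in the same way, using $0\le\bar S^a\le1$. Optimizing over $\lambda$ gives
\begin{equation}\label{eq:rare}
\P(\text{all of $K$ is deviant})\le\delta^{|K|},\qquad\delta:=4q^2\exp\big(-J\eta^2d^{1/3}/(4C_0)\big).
\end{equation}

\emph{Paths with few deviant vertices have small weight.}
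Suppose that $x$ is typical and not deviant. Then the fraction of its neighbors $y$ with $(\sigma_y,\sigma'_y)=(a,b)$ is within $6\eta$ of $v_av_b$. Set $w_y:=1$ if $t=0$, and $w_y:=w(\sigma_y,\sigma'_y)$ if $t>0$. By Lemma~\ref{lem:branching} and $1-e^{-s}\le s$, if $\eta$ is small in terms of $q$ and $\hat J$, then
\[ \sum_{y\sim x}p_{xy}\,w_y/w_x\le\kappa:=0.99 . \]
At an arbitrary vertex the same sum is at most $\frac52J\le\kappa B$, where $B:=3(\hat J+1)$. Summing one step at a time over walks $x=x_0,\dots,x_m$ through typical vertices, we find
\[ \sum_{x_1,\dots,x_m}\ \prod_{i<m}p_{x_ix_{i+1}}B^{-\1\{x_i\text{ is deviant}\}}\le\tfrac54\kappa^m . \]
Fix $\alpha\in(0,1)$ with $B^\alpha\le\kappa^{-1/2}$. Then
\[ \P(E_x\mid\sigma,\sigma')\le\tfrac54\kappa^{m/2}+(J/d)^m\sum_{(\gamma,K_x)}\1_{\{\text{all of $K_x$ is deviant}\}}. \]
Here $\gamma$ runs over self-avoiding paths of $m$ edges from $x$, and $K_x$ over subsets of the first $m$ vertices of $\gamma$ with $|K_x|\ge\alpha m$. There are at most $(4d)^m$ terms.

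For $T$-spread $X$, the events $E_x$, $x\in X$, are independent given the spins. Multiply the last bound over $x\in X$, expand, and use \eqref{eq:rare}. Once $\delta\le1$, this gives
\[ \P\Big(\bigcap_{x\in X}E_x\Big)\le\big(\tfrac54\kappa^{m/2}+(4J\delta^\alpha)^m\big)^{|X|}. \]
Since $m=d^2$ and $\delta\to0$ as $d\to\infty$, we obtain \eqref{eq:seed} for large $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

Let $\beta>\beta_c$. For both $\mu^\fr$ and $\mu^\wi$, the zero percolation has an infinite cluster, so it is not strongly subcritical.

Suppose first that $J\ge J_0$. By Proposition~\ref{prop:largeJ}, color $0$ has density greater than $\frac12$ under both measures, and their swap percolation is strongly subcritical. Also $\theta^\fr\ge(\frac12-\frac1q)/(1-\frac1q)\ge\frac14$.

Suppose now that $J<J_0$. Given all other spins, $\sigma_x=0$ has probability at most $e^J/q$. So in the zero percolation, the expected number of open self-avoiding paths of length $n$ from the origin is at most $(Je^J/q)^n$. It follows that $Je^J\ge q$. Thus $J\ge1$ and $q\le J_0e^{J_0}$, and it suffices to prove the first assertion of the theorem for fixed $q$ and all large $d$.

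If this failed, there would be a sequence of counterexamples with
\[ d\to\infty,\qquad J\to\hat J\in[1,J_0],\qquad\theta^\fr\to t,\qquad\theta^\wi\to t'. \]
We claim that $\pi(t)$ and $\pi(t')$ maximize $\Phi_{\hat J}$. This is the mean-field bound of~\cite{BC}, and we include a short proof. By the variational principle~\cite[Chapter~15]{Geo}, each $\mu\in\{\mu^\fr,\mu^\wi\}$ maximizes
\[ s(\nu)+\tfrac J2\,\nu[S_0\cdot(PS)_0] \]
over translation-invariant measures $\nu$, where $s$ is the entropy per site. Product measures show that the maximum is at least $\max\Phi_J$. On the other hand $s(\mu)\le H(\pi)$, and \eqref{eq:gd} and Lemma~\ref{lem:green} give
\[ \mu\big[\|(PS)_0-\pi\|^2\big]\le qJ^{-1}PGP(0,0)\le Cqd^{-1/3}. \]
Hence $\Phi_J(\pi)\ge\max\Phi_J-o(1)$, which proves the claim.

Proposition~\ref{prop:highd}, applied with $\mu'=\mu$, rules out $t=0$ and $t'=0$. So $t=t'=t_{\hat J}\ge\frac12$. By the same proposition, the swap percolation of $(\mu^\fr,\mu^\wi)$ is strongly subcritical far along the sequence, where also $\theta^\fr\ge\frac14$. This is a contradiction.

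Finally, as the swap percolation has no infinite cluster, Lemma~\ref{lem:swap} with $\Lambda\uparrow\Z^d$ gives $\mu^\fr=\mu^\wi$. Since $\phi^\#(\omega_{xy}=1)=p\,\mu^\#(\sigma_x=\sigma_y)$, we conclude that $\phi^\fr=\phi^\wi$. \qed

\section{Exponential mixing and finitary codings}\label{sec:mixing}

In this section constants may depend on $d,q,\beta$.

\subsection{A stretched-exponential bound}

Call a quantity \emph{negligible} if it is at most $Ce^{-n^c}$ for some $C,c>0$.

\begin{prop}\label{prop:stretched}
Under the assumptions of Theorem~\ref{thm:unique}, $\Delta_n$ is negligible.
\end{prop}
\begin{proof}
Write $\mu=\mu^\fr=\mu^\wi$ and $\pi=\pi(\theta)$. Let $\eta$ be such that \eqref{eq:strong} holds for the swap percolation. Decreasing $\eta$ preserves \eqref{eq:strong}, so we assume that $\eta<\theta/2$. For large $n$, let $R=L_j$ be the largest scale not exceeding $n^{1/(4d)}$, and take $T:=R$. Note that $2^{-2^j}$ is negligible.

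Fix $\xi\in\{\fr,\wi\}$. Sample $\omega$ from $\phi^\xi_{\Lambda_{10n}}$ and color its clusters uniformly, counting wired vertices as connected. Let $\bar\nu$ be the law of the coloring. It is invariant under permutations of the colors and has the Gibbs property in $\Lambda_{10n-1}$. It suffices to show that
\begin{equation}\label{eq:goal}
|\bar\nu(\sigma_0=\sigma_y)-\mu(\sigma_0=\sigma_y)|\quad\text{is negligible for }y\sim0.
\end{equation}

\emph{Step 1: a single color dominates.}
Let $\pi^{(a)}$ be $\pi$ with the colors $0$ and $a$ interchanged. We claim that, outside an event of negligible $\bar\nu$-probability, there is a color $a$ such that
\begin{equation}\label{eq:dominant}
\|\bar S_x-\pi^{(a)}\|_\infty\le\eta\qquad\text{for all }x\in\Lambda_{8n}.
\end{equation}
Let $k:=\lfloor R^{1/(2d)}\rfloor$, and let $f_y$ be the indicator of $y\leftrightarrow\partial\Lambda_k(y)$ in $\omega$. By (R1) and \eqref{eq:pisztora},
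\[ \phi^\zeta_{\Lambda_{2k}}(0\leftrightarrow\partial\Lambda_s,\ f_0=0)\le Ce^{-cs}\qquad\text{for all $s\le k$ and all boundary conditions $\zeta$}. \]
Letting $k\to\infty$ and then $s\to\infty$, we see that $\phi^\zeta_{\Lambda_{2k}}[f_0]\to\theta$ uniformly in $\zeta$. Also $(4k+1)^d\le C\sqrt R$ and $\max_yP^T(x,y)\le C/R$. So by Lemma~\ref{lem:conc}, outside a negligible event, $|(P^Tf)_x-\theta|\le\eta/2$ for all $x\in\Lambda_{8n}$.

By (R2) and \eqref{eq:pisztora}, outside a negligible event, all $y\in\Lambda_{9n}$ with $f_y=1$ lie in one cluster. Let $a$ be its color. The other clusters meeting $\Lambda_{9n}$ have at most $(2k+1)^d$ vertices and are colored independently. Hoeffding's inequality for their colors now gives \eqref{eq:dominant}.

The same argument applies to $\mu$, with $a=0$. Indeed, by (R1) and \eqref{eq:pisztora}, the infinite cluster misses $\Lambda_{9n}$ with negligible probability.

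Fix $x_*\in\partial\Lambda_{5n}$, and let $\nu$ be $\bar\nu$ conditioned on $\|\bar S_{x_*}-\pi\|_\infty\le\eta$. The $q$ events $\{\|\bar S_{x_*}-\pi^{(a)}\|_\infty\le\eta\}$ are disjoint, are related by color symmetry, and cover all but a negligible event. So it suffices to prove \eqref{eq:goal} for $\nu$. Moreover, $\nu$ has the Gibbs property in $\Lambda_{4n}$, and under $\nu$ the event \eqref{eq:dominant} holds with $a=0$ outside a negligible event.

\emph{Step 2: disagreements on the boundary bound the entropy.}
Let $\Q$ be the law of independent $\sigma\sim\nu$ and $\sigma'\sim\mu$ together with their swap percolation. Let $\P$ be the corresponding law with $\sigma\sim\mu$. From now on connections refer to the swap percolation. For $0\le r\le3n$, set
\[ D(r):=\sum_{|x|=r}\Q(x\leftrightarrow\partial\Lambda_{3R}(x)),\qquad F(r):=\sum_{s\le r}D(s). \]
Lemma~\ref{lem:swap} with $\Lambda=\Lambda_{4n}$ gives a coupling $(\tilde\sigma,\sigma')$ of $\nu$ and $\mu$ in which the expected number of disagreements on $\partial\Lambda_r$ is at most $D(r)$. In particular, it suffices to show that $F(1)$ is negligible.

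Let $H_r$ be the relative entropy of $\nu$ with respect to $\mu$, both restricted to $\Lambda_{r-1}$. If two Potts boundary conditions on $\partial\Lambda_r$ differ at $i$ sites, then the ratio of the corresponding measures in $\Lambda_{r-1}$ is at most $e^{2\beta i}$. By joint convexity of relative entropy,
\begin{equation}\label{eq:entropy}
H_r\le2\beta D(r).
\end{equation}

\emph{Step 3: the entropy bounds disagreements in the interior.}
Let $6R\le r\le3n$. Split $R\Z^d\cap\Lambda_{r-5R}$ into $14^d$ classes, each with mutual distances at least $14R=2T+12L_j$. Let $Y$ be the number of $z$ in a given class for which $\cA_j(z)$ occurs. It depends only on the spins and edges in $\Lambda_{r-1}$. Expanding $2^Y=\prod_z(1+\1_{\cA_j(z)})$ and using \eqref{eq:strong}, we get $\log\P[2^Y]\le|\Lambda_r|2^{-2^j}$. The entropy inequality then gives
\[ \Q[Y]\log2\le H_r+|\Lambda_r|2^{-2^j}. \]

By Step~1, outside an event of negligible $\Q$-probability, all vertices of $\Lambda_{4n}$ are typical. In that case, if $x\in\Lambda_{r-6R}$ is connected to $\partial\Lambda_{3R}(x)$, then $\cA_j(z)$ occurs for any $z\in R\Z^d\cap\Lambda_R(x)$. Summing over the classes and using \eqref{eq:entropy}, we obtain
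\[ F(r-6R)\le AR^dD(r)+\ve_n\qquad\text{for }6R\le r\le3n, \]
with $A$ constant and $\ve_n$ negligible.

Let $M:=\lceil2AR^d\rceil$. Averaging over $s+6R<r\le s+6R+M$ and using that $F$ is non-decreasing,
\[ F(s)\le\tfrac12F(s+6R+M)+\ve_n\qquad\text{whenever }s+6R+M\le3n . \]
As $6R+M\le Cn^{1/4}$, we may iterate $\lfloor\sqrt n\rfloor$ times. Thus $F(1)\le2^{-\lfloor\sqrt n\rfloor}|\Lambda_{3n}|+2\ve_n$, which is negligible.
\end{proof}

\subsection{An exponential bound}

The next proposition holds for all $d\ge3$ and $q\ge2$. It adapts to the random-cluster model a doubling argument familiar from monotone spin systems (compare~\cite{AH}).

\begin{prop}\label{prop:exp}
Let $\beta>\beta_c$. If $\Delta_n$ decays faster than every power of $n$, then it decays exponentially.
\end{prop}
\begin{proof}
The sequence $\Delta_n$ is non-increasing, and we set $\Delta_0:=1$. Fix $n\ge2$. For $1\le r\le n$, let $\xi_r$ be the partition of $\partial\Lambda_r$ induced by the edges outside $\Lambda_r$ and the boundary condition on $\Lambda_n$. Let $\Gamma(s)$ be the total variation distance between the laws of $\xi_{n-s}$ under $\phi^\wi_{\Lambda_n}$ and $\phi^\fr_{\Lambda_n}$. By the domain Markov property,
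\begin{equation}\label{eq:submult}
\Delta_n\le\Delta_{n-s}\,\Gamma(s),\qquad0\le s<n.
\end{equation}

Let $w\ge1$, $4w\le s<n$ and $r=n-s$. Let $U$ be the event that $\Lambda_w(x)$ is regular for all $x\in\partial\Lambda_{r+2w}$. By (R2), on $U$ all crossings from $\partial\Lambda_r$ to $\partial\Lambda_{r+3w}$ are connected within this annulus. So on $U$, the edges in $\Lambda_{r+3w}$ determine $\xi_r$.

Let $E$ be an event defined in terms of $\xi_r$. By a monotone coupling, the wired and free probabilities of $E\cap U$ differ by at most $Cn^d\Delta_{s-3w}$. The conditional probability of $E\setminus U$ given the edges outside $\Lambda_{r+4w}$ is a function of $\xi_{r+4w}$, and by \eqref{eq:pisztora} it is at most $Cn^de^{-cw}$. Hence, with $C\ge1$,
\[ \Gamma(s)\le Cn^d\Delta_{s-4w}+Cn^de^{-cw}\,\Gamma(s-4w). \]

Set $a:=c/8$. Take $w=\lceil K\log n\rceil$, with $K$ a constant so large that $Cn^de^{-cw}\le\frac12e^{-4aw}$. Define
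\[ \Psi(s):=\max_{0\le i\le s}e^{-a(s-i)}\Delta_i . \]
Then $\Psi(s)\ge\max(\Delta_s,e^{-as})$ and $\Psi(s-4w)\le e^{4aw}\Psi(s)$. Induction on $s$, starting from the trivial bound $\Gamma\le1$ for $s<4w$, gives
\[ \Gamma(s)\le2Cn^de^{4aw}\Psi(s). \]
By \eqref{eq:submult}, there is a constant $b$ such that $\Delta_n\le n^b\Delta_{n-s}\Psi(s)$ whenever $1\le s<n$.

In the maximum defining $\Psi(2s)$, this bounds the terms with $i>s$ by $(2s)^b\Psi(s)^2$. The terms with $i\le s$ are at most $e^{-as}\Psi(s)\le\Psi(s)^2$. So $u(s):=(4s)^b\Psi(s)$ satisfies $u(2s)\le u(s)^2$. By assumption, $u(s_0)<1$ for some $s_0$. Then $\Delta_{2^is_0}\le u(s_0)^{2^i}$ for all $i$, and monotonicity finishes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:coding} and~\ref{thm:fk}}

\begin{proof}[Proof of Theorem~\ref{thm:fk}]
The two measures coincide for $\beta<\beta_c$, and by Theorem~\ref{thm:unique} also for $\beta>\beta_c$. That theorem and right-continuity give $\theta^\wi(\beta_c)\ge\frac14$, whereas $\theta^\fr(\beta_c)=0$ by Corollary~\ref{cor:free}. So they differ at $\beta_c$. Exponential decay of $\Delta_n$ follows from Propositions~\ref{prop:stretched} and~\ref{prop:exp}.
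\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coding}]
For $\beta<\beta_c$, Harel and Spinka~\cite{HS} showed that the Potts model itself is ffiid with exponential tails, and hence so is its gradient. At $\beta_c$ we have $\phi^\fr\ne\phi^\wi$, so the gradient is not ffiid by~\cite[Theorem~1.1]{RS}.

Let $\beta>\beta_c$ and $\omega\sim\phi$. By~\cite{HS}, in the form used in the proof of~\cite[Theorem~3.1]{RS}, exponential decay of $\Delta_n$ implies that $\omega$ is ffiid with exponential tails. By~\cite[Theorem~2.2]{RS}, the gradient inherits this property provided that each of the following events has probability exponentially small in $r$:
\begin{itemize}
\item the cluster of the origin is finite and reaches $\partial\Lambda_r$;
\item the infinite cluster misses $\Lambda_r$;
\item two vertices of the infinite cluster in $\Lambda_r$ are not connected in $\Lambda_{2r}$.
\end{itemize}
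By (R1), the first two events fail if $\Lambda_k$ is regular for all $k\ge r$. By (R2), the third fails if $\Lambda_r(x)$ is regular for all $x\in\Lambda_r$. The required bounds therefore follow from \eqref{eq:pisztora}.
\end{proof}

\section{Open questions}\label{sec:open}

For the finitely many pairs excluded from Theorems~\ref{thm:coding} and~\ref{thm:fk}, our proofs give uniqueness and exponential tails when $\beta>\beta_c$ and $2d\beta\ge J_0$. Closer to $\beta_c$ they rely on the mean-field approximation, and the margin in Lemma~\ref{lem:branching} is small when $q=3$.

\begin{question}
Does Theorem~\ref{thm:coding} hold for all $d,q\ge3$? Does it hold for $d=q=3$?
\end{question}

For every pair, the gradient is ffiid at all but countably many temperatures. By Theorem~\ref{thm:slab} and Proposition~\ref{prop:exp}, the next question would be settled by a superpolynomial bound on $\Delta_n$.

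\begin{question}
For arbitrary $d,q\ge3$, is the gradient ffiid with exponential tails at almost every $\beta>\beta_c$?
\end{question}

Finally, Lemma~\ref{lem:gd} comes from the spin representation, and so requires an integer cluster weight.

\begin{question}
Does Theorem~\ref{thm:slab} hold for every real $q\ge1$?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.
\bibitem{AH} M.~Aizenman and R.~Holley. Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin--Shlosman regime. In \emph{Percolation Theory and Ergodic Theory of Infinite Particle Systems}. Springer, 1987.
\bibitem{vdB} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152, 1993.
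\bibitem{vdBS} J.~van den Berg and J.~E. Steif. On the existence and nonexistence of finitary codings for a class of random fields. \emph{Ann. Probab.} 27, 1999.
\bibitem{Bis} M.~Biskup. Reflection positivity and phase transitions in lattice spin models. In \emph{Methods of Contemporary Mathematical Statistical Physics}. Springer, 2009.
\bibitem{BC} M.~Biskup and L.~Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238, 2003.
\bibitem{Bod05} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{Bod06} T.~Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields} 135, 2006.
\bibitem{CMR} L.~Chayes, J.~Machta and O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020.
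\bibitem{DT} H.~Duminil-Copin and V.~Tassion. A note on Schramm's locality conjecture for random-cluster models. In \emph{Sojourns in Probability Theory and Statistical Physics II}. Springer, 2019.
\bibitem{EW} R.~S. Ellis and K.~Wang. Limit theorems for the empirical vector of the Curie--Weiss--Potts model. \emph{Stochastic Process. Appl.} 35, 1990.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
\bibitem{Geo} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, 1988.
\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.
\bibitem{GKPPS} T.~S. Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045.
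\bibitem{HS} M.~Harel and Y.~Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. arXiv:1808.02333.
\bibitem{LMMRS} L.~Laanait, A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz and S.~Shlosman. Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation. \emph{Comm. Math. Phys.} 140, 1991.
\bibitem{Pis} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{Rath} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20, 2015.
\bibitem{RS} G.~Ray and Y.~Spinka. Finitary codings for gradient models and a new graphical representation for the six-vertex model. arXiv:1908.09056.
\bibitem{Sev} F.~Severo. Slab percolation for the Ising model revisited. \emph{Electron. Commun. Probab.} 29, 2024. arXiv:2312.06831.
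\bibitem{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\end{thebibliography}

\end{document}
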